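\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\uhp{\mathbb{H}}\def\Sp{{\rm Sp}}\def\tr{{\mathsf t}}
\def\Im{{\rm Im}\,}\def\F{{\cal F}}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}
\begin{center}
{\LARGE\bf Siegel modular forms and a universal property of mirror quintic Calabi-Yau varieties\footnote{Math. classification: 14D07, 32G20, 14J33, 11F46}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this article we show that the modular-type functions of the mirror quintic family come from Siegel modular forms of genus two for its monodromy group $\Gamma$, and that $\Gamma$ alone determines the family. We construct an equivariant holomorphic map from the Siegel upper half space onto the monodromy covering, and we write the Yukawa coupling in terms of the derivatives of one Siegel modular function. With this map we prove that every non-constant polarized variation of Hodge structures of type $(1,1,1,1)$, over any smooth quasi-projective variety, whose monodromy is contained in $\Gamma$, is a pull-back of the mirror quintic family. Thus Griffiths' four dimensional moduli of polarized Hodge structures for $\Gamma$ contains exactly one algebraic family. This universal property also holds for the six other thin hypergeometric families.
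\end{abstract}

\section{Introduction}
The Yukawa coupling of Candelas, de la Ossa, Green and Parkes \cite{can91} generates the virtual numbers of rational curves in a quintic threefold. Movasati \cite{mov} placed it in a differential algebra with seven generators $t_0,\ldots,t_6$, similar to the algebra of quasi-modular forms. He proposed this algebra as an answer to Griffiths' problem \cite{gr70} of finding automorphic functions for the moduli of polarized Hodge structures. Two features of the classical theory remained without a counterpart. First, classical automorphic forms live on Hermitian symmetric domains, and the period domain $D$ of mirror quintics is not of this kind. Second, a modular curve is the full moduli of Hodge structures attached to its group. For the quintic monodromy group $\Gamma$, the moduli $\Gamma\backslash D$ has dimension four and is not algebraic \cite{grt}, and mirror quintics fill only a curve in it. The aim of the present text is to recover both features.

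Let $\Omega=[x_{11},x_{21},x_{31},x_{41}]^\tr$ be the integral basis of solutions of
\begin{equation}\label{pf}
\theta^4-z(\theta+\tfrac15)(\theta+\tfrac25)(\theta+\tfrac35)(\theta+\tfrac45)=0,\qquad \theta=z\frac{\partial}{\partial z},
\end{equation}
used in \cite{mov}, and let $x_{ij}=\theta^{j-1}x_{i1}$. The monodromies around $z=0$ and $z=1$ are
$$
M_0=\begin{pmatrix}1&1&0&0\\0&1&0&0\\5&5&1&0\\0&-5&-1&1\end{pmatrix},\qquad
M_1=\begin{pmatrix}1&0&0&0\\0&1&0&1\\0&0&1&0\\0&0&0&1\end{pmatrix}.
$$
They generate $\Gamma\subset\Sp(4,\Z)$. By a theorem of Brav and Thomas \cite{bt}, $\Gamma\cong\Z*\Z/5\Z$. Hence $\Gamma$ is thin, that is, of infinite index, and the monodromy covering $\uhp$ is biholomorphic to the upper half plane. The quotient $\Gamma\backslash\uhp$ has two cusps $z=0,1$ and an elliptic point $z=\infty$ of order five. Each $w\in\uhp$ gives a Hodge structure on $\Z^4$. Its middle Hodge filtration $F^2(w)$ is spanned by $\Omega$ and $\theta\Omega$ when $z\ne\infty$. We put
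$$
\tau_0=\frac{x_{11}}{x_{21}},\quad \tau_1=\frac{x_{31}}{x_{21}},\quad \tau_2=\frac{x_{41}}{x_{21}},\quad \tau_3=\frac{\partial\tau_1}{\partial\tau_0},
$$
and we normalize the Yukawa coupling by
$$
Y=\frac{\partial\tau_3}{\partial\tau_0}=5+2875\,e^{2\pi i\tau_0}+\cdots.
$$

Let $\uhp_2$ be the Siegel upper half space of matrices
$Z=\left(\begin{smallmatrix}Z_1&Z_2\\Z_2&Z_3\end{smallmatrix}\right)$ with $\Im Z>0$. To $Z$ we attach the plane $E_Z=\{(a,-Za)\mid a\in\C^2\}\subset\C^4$. The rule $E_{\gamma Z}=\gamma E_Z$ gives the action
$$
\gamma Z=(\gamma_4Z-\gamma_3)(\gamma_1-\gamma_2Z)^{-1},\qquad
\gamma=\begin{pmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{pmatrix}\in\Sp(4,\R),
$$
which is the usual action of $\gamma^{-\tr}$.

\begin{theo}\label{main1}
For every $Z\in\uhp_2$ there is exactly one $w\in\uhp$ such that $E_Z\cap F^2(w)\neq0$. The resulting map
$$
\Pi:\uhp_2\to\uhp,\qquad Z\mapsto w,
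$$
is a $\Gamma$-equivariant surjective holomorphic submersion.
\end{theo}

In the coordinate $\tau_0$ the equation which defines $\Pi$ is
\begin{equation}\label{cone}
\det(Z+\F)=0,\qquad
\F:=\begin{pmatrix}\tau_3&\tau_1-\tau_0\tau_3\\ \tau_1-\tau_0\tau_3&\tau_2-\tau_0\tau_1+\tau_0^2\tau_3\end{pmatrix}.
\end{equation}
Through $\Pi$ we regard all functions on $\uhp$ as functions on $\uhp_2$. By a Siegel modular form of weight $k$ for $\Gamma$ we mean a holomorphic function $G$ on $\uhp_2$ such that $G(\gamma Z)=\det(\gamma_1-\gamma_2Z)^kG(Z)$ for $\gamma\in\Gamma$, and such that $|G|\det(\Im Z)^{k/2}$ grows at most exponentially with the distance to a base point. Let $\partial_j=\partial/\partial Z_j$ and
$$
\Delta(Z,w):=\det\left[\begin{pmatrix}x_{31}&x_{32}\\x_{41}&x_{42}\end{pmatrix}+Z\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}\right].
$$

\begin{theo}\label{main2}
The functions
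$$
G_1:=\frac{1}{(1-z)\,\theta\Delta}\Big|_{w=\Pi(Z)},\qquad G_5:=zG_1^5
$$
are Siegel modular forms for $\Gamma$ of weights $1$ and $5$. Put
$$
J:=\frac{G_5}{G_1^5},\qquad s:=\frac{\partial_2J}{2\,\partial_3J},\qquad \delta:=\partial_2-2s\,\partial_3 .
$$
Then the mirror coordinate and the Yukawa coupling are
\begin{equation}\label{yuk}
\tau_0=s+\frac{2\,\delta s}{\delta\log\partial_3J},\qquad
Y=\frac{-1}{(s-\tau_0)^2\,\partial_3\tau_0}.
\end{equation}
If $\cal K$ is the field generated over $\C$ by $J$ and all its partial derivatives, then $t_0^2\in\cal K$ and $t_0,t_1,\ldots,t_6\in{\cal K}(t_0)$.
\end{theo}

The second equality in (\ref{yuk}) is the analogue of the expression of $E_4$ in terms of the $j$-function and its derivative. We emphasize that $G_1$ and $G_5$ are modular for the thin group $\Gamma$. Nothing is claimed about congruence subgroups.

We now come to the main result. Let $D$ be the period domain of polarized Hodge structures on $\Z^4$ of weight three and type $(1,1,1,1)$, and let $P:\uhp\to D$ be the period map of mirror quintics. A holomorphic map to $D$ is called horizontal if it satisfies Griffiths transversality.

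\begin{theo}\label{main3}
Let $S$ be a smooth connected quasi-projective variety over $\C$ with universal covering $\tilde S$, and let $\rho:\pi_1(S)\to\Gamma$ be any homomorphism.
\begin{enumerate}
\item For every non-constant $\rho$-equivariant horizontal holomorphic map $P':\tilde S\to D$ there is a unique map $f:\tilde S\to\uhp$ with $P'=P\circ f$. It is holomorphic and $\rho$-equivariant, and $z\circ f$ defines an algebraic morphism $S\to\mathbb P^1\setminus\{0,1\}$.
\item Every $\rho$-equivariant holomorphic map $\tilde S\to\uhp_2$ is constant.
\end{enumerate}
\end{theo}

There is no hypothesis on the kernel of $\rho$, on the index of its image, or on the local monodromies. The mirror quintic line is therefore the moduli of all Hodge structures of this type which move in an algebraic family with monodromy in $\Gamma$. Movasati's functions, which live on the bundle of Hodge frames over this line, are attached to $\Gamma$ in the same sense as quasi-modular forms are attached to ${\rm SL}(2,\Z)$. For example, in a family of Calabi-Yau threefolds with $h^{2,1}=1$, non-constant periods and monodromy in $\Gamma$, every fiber has the Hodge structure of a mirror quintic.

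Simpson \cite{sim} conjectured that a local system which underlies a polarizable integral variation of Hodge structures is of geometric origin. We obtain this for all irreducible local systems with monodromy in $\Gamma$, rigid or not.

\begin{coro}\label{cor}
Let $S$ and $\rho$ be as above, and assume that the local system $V$ with fiber $\C^4$ defined by $\rho$ is irreducible. The following conditions, each required on some non-empty Zariski open subset of $S$, are equivalent:
\begin{enumerate}
\item[(a)] $V$ underlies a polarizable complex variation of Hodge structures;
\item[(b)] $V$ is a direct summand of the cohomology of a smooth projective family;
\item[(c)] $V$ is the pull-back of the local system of (\ref{pf}) by a non-constant rational function.
\end{enumerate}
If they hold, then the image of $\rho$ has finite index in $\Gamma$.
\end{coro}

The closest earlier work is that of Filip \cite{fil}. He recognized the non-vanishing of the middle Kodaira-Spencer map, his Assumption A, as the property which separates the seven thin hypergeometric families from the seven arithmetic ones. He proved that a \emph{real} Lagrangian plane meets at most one $F^2(w)$, and that the planes which meet one form a circle bundle over $\uhp$. We borrow his hypothesis and his incidence relation. Theorem \ref{main1} is the holomorphic counterpart of his theorem in the interior of $\uhp_2$. Siegel modularity of the quintic periods was considered in \cite{abk} and \cite{yz}, by means of a non-holomorphic map in the opposite direction, from $\uhp$ to $\uhp_2$.

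As for Theorem \ref{main3}, Deligne \cite{del} showed that an irreducible local system on a \emph{fixed} variety carries essentially one variation. Here no map from $S$ to the $z$-line is given, and the point is to produce it. Labourie \cite{lab} and Collier \cite{col} recover a complex structure from a Hitchin or maximal representation of a closed surface group in $\Sp(4,\R)$. Infinitesimal results which include Filip's variations over closed surfaces are in \cite{ctw}. The quintic representation is not maximal, and our $\rho$ may have a large kernel. To our knowledge Theorems \ref{main1}--\ref{main3} are new.

The idea behind Theorem \ref{main3} is the following. Weil's intermediate Jacobian gives a non-holomorphic map $W:D\to\uhp_2$, and $f=\Pi\circ W\circ P'$ is the only candidate. A pointwise estimate shows that $f$ does not increase a certain area. Positivity of intersections shows that it does not decrease the total area. Equality then forces $P'=P\circ f$.

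The text is organized as follows. In \S\ref{s2} we fix moving frames and estimate the Kodaira-Spencer maps at the cusps. In \S\ref{s3} we prove Theorems \ref{main1} and \ref{main2}. In \S\ref{s4} we prove Theorem \ref{main3} and Corollary \ref{cor}, and we treat the other thin families.

\section{Hodge structures}\label{s2}
In this section we collect the local formulas which we need. For a complex $1$-form $\xi$ we write $[\xi]:=i\,\xi\wedge\bar\xi$. On a Riemann surface we have $[\xi]=[\xi^{1,0}]+[\xi^{0,1}]$, where the first term is $\geq0$ and the second is $\le0$.

\subsection{Period domain}
On $\C^4=\C^2\oplus\C^2$ consider the symplectic form and the Hermitian form
$$
\langle(a,b),(a',b')\rangle=a^\tr b'-b^\tr a',\qquad h(u,v)=-i\langle u,\bar v\rangle .
$$
We have $h(\bar u,\bar v)=-h(v,u)$. A point of $D$ is an $h$-orthogonal decomposition of $\C^4$ into lines $H^{3,0},H^{2,1},H^{1,2},H^{0,3}$, with $\overline{H^{p,q}}=H^{q,p}$, on which $h$ has the signs $-,+,-,+$. These are the signs for mirror quintics, because
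$h(\Omega,\Omega)\sim-\frac{20}{3}|x_{21}|^2(\Im\tau_0)^3$ as $z\to0$. We denote the Hodge norm by $\|\cdot\|$.

Along a horizontal holomorphic map to $D$ choose smooth unit sections $e_0$ of $H^{3,0}$ and $e_1$ of $H^{2,1}$. Transversality and orthogonality give
\begin{equation}\label{frame}
de_0=i\mu_0e_0+\beta e_1,\qquad de_1=\bar\beta e_0+i\mu_1e_1+\alpha\bar e_1,
\end{equation}
where $\mu_0,\mu_1$ are real $1$-forms and $\alpha,\beta$ have type $(1,0)$. The forms $\beta$ and $\alpha$ represent the holomorphic Kodaira-Spencer maps $H^{3,0}\to H^{2,1}$ and $H^{2,1}\to H^{1,2}$. From $d^2=0$ we get
\begin{equation}\label{curv}
d\mu_0=-[\beta],\qquad d\mu_1=[\beta]-[\alpha].
\end{equation}
We use the Schwarz lemma of \cite{gs}: a horizontal holomorphic map from the disc to $D$, or a holomorphic map from the disc to $\uhp_2$, is Lipschitz for the Poincar\'e metric, with a universal constant. In particular, $\alpha$ and $\beta$ are bounded in the Poincar\'e metric.

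\subsection{Lagrangian planes}
For sections $u,v$ of a smooth family of Lagrangian planes in $\C^4$ put
$$
Q_{uv}:=-i\langle u,dv\rangle .
$$
This $1$-form is symmetric in $u,v$ and bilinear over functions. If $u$ is a section of two such families, then $Q_{uu}$ can be computed in either of them. For the family $F^2=H^{3,0}\oplus H^{2,1}$, the equalities (\ref{frame}) give
\begin{equation}\label{QF}
Q_{uu}=c^2\alpha\qquad\text{if }u=ce_1+\sigma e_0 .
\end{equation}

The planes $E_Z$ are exactly the Lagrangian planes on which $h$ is positive definite. For $u=(a,-Za)$ we have $h(u,u)=2a^\tr(\Im Z)\bar a$ and $Q_{uu}=i\,a^\tr dZ\,a$. For an $h$-orthonormal frame $u,v$ of $E_Z$ the Siegel metric is $|Q_{uu}|^2+2|Q_{uv}|^2+|Q_{vv}|^2$, and we can write
\begin{equation}\label{frameE}
\begin{aligned}
du&=i\nu u+\chi v+Q_{uu}\bar u+Q_{uv}\bar v,\\
dv&=-\bar\chi u+i\lambda v+Q_{uv}\bar u+Q_{vv}\bar v,
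\end{aligned}
\end{equation}
with $\nu,\lambda$ real. Again from $d^2=0$ we get
\begin{equation}\label{omega}
-d(\nu+\lambda)=\omega:=[Q_{uu}]+2[Q_{uv}]+[Q_{vv}].
\end{equation}
The K\"ahler form $\omega$ does not depend on the frame.

\subsection{The cusps}
From now on $e_j,\mu_j,\alpha,\beta$ refer to the period map $P$ of mirror quintics.

\begin{prop}\label{cusps}
The forms $\alpha$ and $\beta$ have no zeros on $\uhp$, and the Poincar\'e norm of $\alpha$ is bounded below by a positive constant. In particular, the metric $|\alpha|^2$ is complete and $|\beta|\le C|\alpha|$ for some constant $C$.
\end{prop}

\begin{proof}
The equation (\ref{pf}) gives the classical identity $\langle\theta\Omega,\theta^2\Omega\rangle=\kappa/(1-z)$ with a constant $\kappa\neq0$, see \cite{can91}. Let $m$ be the $H^{2,1}$ component of $\theta\Omega$. By (\ref{frame}) and (\ref{QF}),
\begin{equation}\label{ab}
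\|m\|=|\beta(\theta)|\,\|\Omega\|,\qquad \|m\|^2\,|\alpha(\theta)|=\frac{|\kappa|}{|1-z|}.
\end{equation}
Thus $\alpha$ and $\beta$ do not vanish where $z\ne\infty$. At an elliptic point $\psi=z^{-1/5}$ is a coordinate, $\theta=-\frac15\psi\,\partial_\psi$, and $\Omega$ vanishes to order one. So (\ref{ab}) shows that $|\beta(\partial_\psi)|^2|\alpha(\partial_\psi)|\neq0$ there.

The Poincar\'e norm of $\alpha$ is $\Gamma$-invariant, so it remains to bound it near the two cusps. Let $\zeta=z$ or $\zeta=1-z$, and $y=-\log|\zeta|$. The Poincar\'e length element is comparable to $|d\zeta|/(|\zeta|y)$. By (\ref{ab}) it suffices to prove $\|m\|^2=O(y)$.

We use Schmid's norm estimates \cite[\S6]{sch} in the following form. Let the local monodromy be $e^N$ with $N^{k+1}=0$, and let $g(\zeta)$ be a holomorphic vector at $\zeta=0$. Then the squared Hodge norm of $\exp(\frac{\log\zeta}{2\pi i}N)g$ is $O(y^k)$. If $g(0)\neq0$, it is at least a constant times $y^{-k}$.

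At $z=0$ we have $k=3$, so $\|\Omega\|^2=O(y^3)$. The Schwarz lemma gives $\beta(\theta)=O(1/y)$, and hence $\|m\|^2=O(y)$. At $z=1$ we have $k=1$ and the exponents are $0,1,1,2$. Thus $\Omega=\exp(\frac{\log\zeta}{2\pi i}N)g$ with $g$ holomorphic and $g(0)\neq0$. The vanishing period $x_{41}$ is zero at $z=1$, that is, $Ng(0)=0$. So
$$
\partial_\zeta\Omega=\exp\Big(\frac{\log\zeta}{2\pi i}N\Big)\Big(g'+\frac{Ng}{2\pi i\zeta}\Big)
$$
is of the same form, and $\|m\|^2\le\|\theta\Omega\|^2=O(y)$.
\end{proof}

Since $\|\Omega\|^{-2}=O(y)$ at $z=1$, the proof also gives $\beta(\theta)=O(y)$ at both cusps.

\section{Siegel upper half space}\label{s3}
In this section we construct $\Pi$ and compute with it.

\subsection{Adapted frames}\label{adapted}
Fix $w\in\uhp$. For $\sigma_1,\sigma_2\in\C$ put $c_j=\sqrt{1+|\sigma_j|^2}$ and
\begin{equation}\label{uv}
u=c_1e_1+\sigma_1e_0,\qquad n=\bar\sigma_1e_1+c_1e_0,\qquad v=c_2\bar n+\sigma_2n .
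\end{equation}
The vectors $u,n,\bar u,\bar n$ are $h$-orthogonal, with squares $1,-1,-1,1$.

The form $h$ is indefinite on $F^2(w)$. So if $E_Z$ meets $F^2(w)$, the intersection is a positive line, and it is spanned by $u$ for a unique $\sigma_1$. Since $E_Z$ is Lagrangian, the orthogonal complement of $u$ in $E_Z$ is also orthogonal to $\bar u$. It is therefore a positive line in the span of $n$ and $\bar n$, and it is spanned by $v$ for a unique $\sigma_2$. Conversely, $u$ and $v$ are always an orthonormal basis of a positive Lagrangian plane. In this way $(\sigma_1,\sigma_2)\in\C^2$ parameterizes the planes $E_Z$ which meet $F^2(w)$.

\subsection{Proof of Theorem \ref{main1}}
Let ${\cal I}\subset\uhp\times\uhp_2$ be the closed set of pairs $(w,Z)$ with $E_Z\cap F^2(w)\neq0$. The frames $e_0,e_1$ exist globally on $\uhp$. By \S\ref{adapted}, $\cal I$ is a continuous image of $\uhp\times\C^2$, and so it is connected.

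Near a point $(w_0,Z_0)$, the set $\cal I$ is the zero locus of the determinant of the pairing $\langle\cdot,\cdot\rangle$ between holomorphic frames of $E_Z$ and $F^2(w)$. Choose these frames equal to $u,v$ and $u,n$ at $(w_0,Z_0)$. At this point the only non-zero entry of the pairing matrix is $\langle v,n\rangle=ic_2$. By (\ref{QF}), the differential of the determinant in the $w$ direction is therefore
\begin{equation}\label{simple}
ic_1^2\alpha\cdot ic_2=-c_1^2c_2\,\alpha\neq0 .
\end{equation}
Hence $\cal I$ is a complex manifold and ${\cal I}\to\uhp_2$ is a local biholomorphism.

On $\cal I$ the vector $u$ is a section of both families of planes, and so
\begin{equation}\label{key}
c_1^2\,\alpha=Q_{uu},
\end{equation}
where the right hand side is computed in $E_Z$. Since $c_1\geq1$, the $|\alpha|$-length of the first component of a path in $\cal I$ is at most the Siegel length of its second component. The metric $|\alpha|^2$ is complete and $\cal I$ is closed. It follows that every segment in the convex set $\uhp_2$ can be lifted to $\cal I$, starting from any lift of its initial point. Lifting the segments which start at one point gives a continuous section of ${\cal I}\to\uhp_2$. Its image is open and closed, so it is all of $\cal I$.

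Thus $\cal I$ is the graph of a holomorphic map $\Pi$. It is equivariant by uniqueness, surjective by \S\ref{adapted}, and a submersion by (\ref{key}).\qed

\medskip
By (\ref{key}) and Proposition \ref{cusps}, $\Pi$ is Lipschitz for the Poincar\'e metric on $\uhp$. Define the $\Sp(4,\R)$-equivariant map
$$
W:D\to\uhp_2,\qquad E_{W(H)}=H^{2,1}\oplus H^{0,3}.
$$
This plane meets $F^2$, and hence
\begin{equation}\label{retract}
\Pi\circ W\circ P={\rm id}_\uhp .
\end{equation}

\subsection{The forms $G_1$ and $G_5$}
The function $\Delta$ is the determinant of the pairing between the columns of
$\left(\begin{smallmatrix}I\\-Z\end{smallmatrix}\right)$ and the vectors $\Omega,\theta\Omega$. For $\gamma\in\Gamma$ we have $\Omega(\gamma w)=\gamma\Omega(w)$ and
$\gamma\left(\begin{smallmatrix}I\\-Z\end{smallmatrix}\right)=\left(\begin{smallmatrix}I\\-\gamma Z\end{smallmatrix}\right)(\gamma_1-\gamma_2Z)$. Therefore
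$$
\Delta(\gamma Z,\gamma w)=\det(\gamma_1-\gamma_2Z)^{-1}\Delta(Z,w).
$$
Since $\theta$ and $z$ are invariant, this gives the functional equations of $G_1$ and $G_5$.

The columns of $\left(\begin{smallmatrix}I\\-Z\end{smallmatrix}\right)$ have Gram matrix $2\,\Im Z$. The bivector $\Omega\wedge\theta\Omega$ is $u\wedge n$ times a number of modulus $\|\Omega\|\|m\|$. So (\ref{simple}) gives, at $w=\Pi(Z)$ with $z\neq\infty$,
$$
|\theta\Delta|=\det(2\,\Im Z)^{1/2}\,\|\Omega\|\,\|m\|\,c_1^2c_2\,|\alpha(\theta)|.
$$
By (\ref{ab}) this is equivalent to
$$
|G_1|\det(2\,\Im Z)^{1/2}=\frac{|\beta(\theta)|}{|\kappa|\,c_1^2c_2}.
$$
Near an elliptic point $|\beta(\theta)|$ is comparable to $|z|^{-1/5}$. Hence $G_1$ and $G_5$ are locally bounded, and so holomorphic on $\uhp_2$. Finally, $\beta(\theta)=O(y)$ at the cusps, $\log y$ is Lipschitz for the Poincar\'e metric, and $\Pi$ is Lipschitz. This proves the growth condition.

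\subsection{The Yukawa coupling}
It is enough to prove (\ref{yuk}) on a non-empty open set, so we assume that $\tau_0$ is a coordinate. Transversality gives $\partial\tau_2/\partial\tau_0=\tau_1-\tau_0\tau_3$. It follows that $F^2=\{(a,\F a)\}$, with $\F$ as in (\ref{cone}), and that
$$
\frac{\partial\F}{\partial\tau_0}=Y\begin{pmatrix}1&-\tau_0\\-\tau_0&\tau_0^2\end{pmatrix}.
$$
The matrix $Z+\F$ has rank one. Its first entry $r$ is not identically zero, because the fibers of $\Pi$ have dimension two. Where $r\neq0$ we write
$$
Z=-\F(\tau_0)+r\begin{pmatrix}1&-s\\-s&s^2\end{pmatrix}.
$$
Then $\tau_0,r,s$ are local coordinates on $\uhp_2$. We differentiate this equality and evaluate it on the vector $(s,1)$:
$$
s^2dZ_1+2s\,dZ_2+dZ_3=-Y(s-\tau_0)^2d\tau_0 .
$$
This proves the formula for $Y$. Since $J=z$ depends only on $\tau_0$, it also gives
$$
(\partial_1J,\partial_2J,\partial_3J)=-\frac{\partial z/\partial\tau_0}{Y(s-\tau_0)^2}\,(s^2,2s,1).
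$$
So $s$ is the function defined in Theorem \ref{main2}. In our coordinates $\partial/\partial s=-r\delta$. Thus $\delta\tau_0=0$, $\delta s=-1/r$, and
$\delta\log\partial_3J=-2\,\delta s/(s-\tau_0)$. This proves the formula for $\tau_0$.

On functions of $w$ the derivation $\theta$ acts as $(J/\partial_3J)\partial_3$. We have $t_0=x_{21}$, and the identity $\langle\theta\Omega,\theta^2\Omega\rangle=\kappa/(1-z)$ reads
$$
t_0^2\,Y\,(\theta\tau_0)^3=\frac{\kappa}{1-J}.
$$
So $t_0^2\in\cal K$, and ${\cal K}(t_0)$ contains $x_{2j}=\theta^{j-1}t_0$ and $x_{1j}=\theta^{j-1}(\tau_0t_0)$. The $t_i$ are defined in \cite[Theorem 1]{mov} as polynomials in these functions and $z$. This completes the proof of Theorem \ref{main2}.\qed

\section{Variations with monodromy in $\Gamma$}\label{s4}
We first compare the connection forms on the two sides of $\Pi$. Their differences turn out to be bounded. This will allow us to integrate over an open curve with no knowledge of its local monodromies.

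\subsection{Connection forms}
We pull back $e_j,\mu_j,\alpha,\beta$ to $\uhp_2$ by $\Pi$ and keep their names. We use the frame $u,v$ of $E_Z$ given by (\ref{uv}), with the forms $\nu,\lambda,\chi$ of (\ref{frameE}).

\begin{prop}\label{bounded}
We have
\begin{equation}\label{chi}
\chi=-\frac{\bar\sigma_2}{c_2}\,Q_{uv}-\frac{\bar\sigma_1}{c_1c_2}\,Q_{uu}.
\end{equation}
The forms $\vartheta_1:=\nu-\mu_1$ and $\vartheta_0:=\lambda+\mu_0$ are $\Gamma$-invariant and bounded in the Siegel metric. They satisfy
\begin{equation}\label{exact}
d\nu=[\beta]-[\alpha]+d\vartheta_1,\qquad
\omega=[\alpha]-2[\beta]-d(\vartheta_0+\vartheta_1).
\end{equation}
\end{prop}

\begin{proof}
From (\ref{frame}), (\ref{uv}) and $\bar e_1=c_1\bar u-\bar\sigma_1\bar n$ we get
\begin{align*}
du&=i\nu u+\varepsilon n+c_1^2\alpha\,\bar u-c_1\bar\sigma_1\alpha\,\bar n,\\
dn&=\bar\varepsilon u+i\nu'n+c_1\bar\sigma_1\alpha\,\bar u-\bar\sigma_1^2\alpha\,\bar n,
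\end{align*}
for some $1$-forms $\varepsilon$ and $\nu'$. Since $u\wedge n=e_1\wedge e_0$, we have $\nu+\nu'=\mu_0+\mu_1$. The first equality gives
$$
Q_{uv}=c_2\varepsilon+\sigma_2c_1\bar\sigma_1\alpha,\qquad
\chi=h(du,v)=-\bar\sigma_2\varepsilon-c_2c_1\bar\sigma_1\alpha .
$$
Eliminating $\varepsilon$ and using (\ref{key}) we obtain (\ref{chi}).

Recall that $c_j\ge1$ and $|\sigma_j|<c_j$. By (\ref{key}), $c_1^2\alpha$ is bounded. Hence $\varepsilon$ is bounded, and so is $\beta$ by Proposition \ref{cusps}. Differentiating $c_1=h(u,e_1)$ and $c_2=h(v,\bar n)$ gives
\begin{align*}
dc_1&=i(\nu-\mu_1)c_1+\bar\sigma_1\varepsilon-\sigma_1\beta,\\
dc_2&=i(\lambda+\nu')c_2+\bar\sigma_2Q_{vv}+\sigma_2\bar\sigma_1^2\alpha .
\end{align*}
We take imaginary parts and divide by $c_1$ and $c_2$ respectively. This shows that $\vartheta_1$ and $\lambda+\nu'=\vartheta_0-\vartheta_1$ are bounded.

If $e_j$ is multiplied by $e^{i\phi_j}$, then $u$ is multiplied by $e^{i\phi_1}$ and $v$ by $e^{-i\phi_0}$. So $\vartheta_0$ and $\vartheta_1$ do not depend on the frames, and hence they are $\Gamma$-invariant. The equalities (\ref{exact}) follow from (\ref{curv}) and (\ref{omega}).
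\end{proof}

\subsection{Integration on open curves}
Until \S\ref{end}, $S$ is a smooth connected algebraic curve which is covered by the disc. We give it the Poincar\'e metric.

\begin{prop}\label{liouville}
Let $R\ge0$ be a continuous $2$-form, $\Theta$ a bounded smooth real $1$-form, and $\varphi\le0$ a locally integrable function on $S$. If $R\le i\partial\bar\partial\varphi+d\Theta$ as currents, then $R=0$.
\end{prop}

\begin{proof}
Choose a smooth function $y\geq0$ on $S$ which equals $-\log|\zeta|$ near each puncture, where $\zeta$ is a local coordinate. We test the inequality against $g_T=\max(0,1-y/T)^3$. The form $i\partial\bar\partial g_T$ is the sum of a non-negative form and of $O(1/T)$ times the compactly supported form $i\partial\bar\partial y$. Since $\varphi\le0$, we get $\int\varphi\,i\partial\bar\partial g_T\le O(1/T)$. Near a puncture $|dy|$ is comparable to $y$, and the area form to $y^{-2}dy\,d\arg\zeta$. So $\int dg_T\wedge\Theta=O(T^{-1}\log T)$. Therefore $\int g_TR\to0$ as $T\to\infty$, while $g_T$ increases to $1$.
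\end{proof}

We write $R\sim R'$ if $R-R'$ is the differential of a bounded smooth real $1$-form on $S$. By Proposition \ref{liouville}, $R\geq0$ and $R\sim0$ imply $R=0$. If $Z:\tilde S\to\uhp_2$ is smooth, Lipschitz and $\rho$-equivariant, then the pull-backs of $\vartheta_0,\vartheta_1$ descend to bounded forms on $S$. Omitting $Z^*$ from the notation, we get from (\ref{exact})
\begin{equation}\label{sim}
d\nu\sim[\beta]-[\alpha],\qquad \omega\sim[\alpha]-2[\beta].
\end{equation}

\subsection{Weight one}\label{w1}
Let $Z:\tilde S\to\uhp_2$ be holomorphic and $\rho$-equivariant. It is Lipschitz by the Schwarz lemma, and all the forms $Q$ have type $(1,0)$. By (\ref{key}), $\omega\ge[Q_{uu}]\ge[\alpha]$. Hence $\omega-[\alpha]+2[\beta]$ is a sum of two non-negative forms, and by (\ref{sim}) both vanish. From $\beta=0$ we see that $\Pi\circ Z$ is constant. Then $\omega=[\alpha]=0$, and $Z$ is constant.

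\subsection{Weight three}\label{w3}
Let $P':\tilde S\to D$ be as in Theorem \ref{main3}. We denote its data in (\ref{frame}) by $e_j',\mu_j',\alpha',\beta'$. Put $Z=W\circ P'$ and $f=\Pi\circ Z$. We prove that $P'=P\circ f$.

The vectors $e_1',\bar e_0'$ are an orthonormal frame of $E_Z$. By (\ref{frame}), the matrix of $Q$ in this frame is
$$
\begin{pmatrix}\alpha'&\bar\beta'\\ \bar\beta'&0\end{pmatrix}.
$$
So $Z$ is Lipschitz, $\omega=[\alpha']-2[\beta']$, and (\ref{sim}) gives
\begin{equation}\label{toledo}
[\alpha']-2[\beta']\sim[\alpha]-2[\beta].
\end{equation}
Write $u=ae_1'+b\bar e_0'$ and $v=a_1e_1'+b_1\bar e_0'$. The four coefficients have modulus at most one, and
\begin{equation}\label{Qprime}
c_1^2\alpha=Q_{uu}=a^2\alpha'+2ab\,\bar\beta',\qquad
Q_{uv}=aa_1\alpha'+(ab_1+ba_1)\bar\beta'.
\end{equation}
The first of these equalities gives the pointwise estimate
\begin{equation}\label{R}
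R:=[\alpha']-[\alpha]=\Big(1-\frac{|a|^4}{c_1^4}\Big)[\alpha']+\frac{4|ab|^2}{c_1^4}\,[\beta']\ \ge\ 0 .
\end{equation}

\emph{Step 1: $a$ is not identically zero.} Otherwise $\alpha=0$ by (\ref{Qprime}), and so $\beta=0$. Moreover $u=b\bar e_0'$, which gives $d\nu=-d\mu_0'=[\beta']$. By (\ref{sim}) we get $\beta'=0$, and then by (\ref{toledo}) we get $\alpha'=0$. This contradicts the hypothesis that $P'$ is not constant.

\emph{Step 2: $R=0$.} We differentiate $a=h(u,e_1')$, using (\ref{frame}) and (\ref{frameE}):
$$
da=i(\nu-\mu_1')\,a+a_1\chi .
$$
By (\ref{chi}) and (\ref{Qprime}), the $(1,0)$ part of $\chi$ is divisible by $a$. More precisely,
\begin{equation}\label{CR}
\partial a=\big(i(\nu-\mu_1')^{1,0}+\xi\big)\,a,\qquad
\xi:=-a_1\Big(\frac{\bar\sigma_2}{c_2}\,a_1+\frac{\bar\sigma_1}{c_1c_2}\,a\Big)\alpha' .
\end{equation}
The form $\xi$ is smooth and $|\xi|\le2|\alpha'|$, so it is bounded. Locally we can solve $\partial k=i(\nu-\mu_1')^{1,0}+\xi$ with a smooth function $k$. Then $a=e^k\bar g$ with $g$ holomorphic. By Step 1 and connectedness, the zeros of $a$ are isolated. Away from them (\ref{CR}) shows that $\xi$ does not depend on the frames. Hence $\xi$, like $|a|$, descends to $S$. Since $\log|g|^2$ is subharmonic, we have as currents
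$$
i\partial\bar\partial\log|a|^2\ \ge\ i\partial\bar\partial(k+\bar k)=d(\nu-\mu_1')+2\,d\,\Im\xi .
$$
By (\ref{sim}) and (\ref{curv}), the right hand side is $\sim([\alpha']-[\beta'])-([\alpha]-[\beta])$. By (\ref{toledo}), twice this form is $\sim R$. Thus
$$
R\le i\partial\bar\partial\log|a|^4+d\Theta
$$
with $\Theta$ bounded. Since $\log|a|\le0$, Proposition \ref{liouville} gives $R=0$.

\emph{Step 3: conclusion.} Suppose that $\alpha'$ vanishes identically. Then $R=0$ gives $ab\beta'=0$, so $\alpha=\beta=0$ by (\ref{Qprime}), and $\beta'=0$ by (\ref{toledo}). This is again impossible. So the zeros of $\alpha'$ are isolated, and (\ref{R}) gives $|a|=c_1=1$ everywhere. Hence $b=\sigma_1=0$ and $e_1=u=ae_1'$. In other words, $P'$ and $P\circ f$ have the same line $H^{2,1}$.

Now $\alpha=a^2\alpha'$ has type $(1,0)$ and is not identically zero. So $f$ is holomorphic and non-constant, and the zeros of $\beta$ on $\tilde S$ are isolated. We choose $e_1'=e_1$ and compare the two expressions (\ref{frame}) for $de_1$. This gives $\bar\beta e_0=\bar\beta'e_0'$. The lines $H^{3,0}$ therefore agree on a dense set, and $P'=P\circ f$.

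\subsection{Proof of Theorem \ref{main3} and Corollary \ref{cor}}\label{end}
Let $S$ be arbitrary. Every tangent vector of $S$ is tangent to a smooth connected locally closed algebraic curve in $S$. After removing finitely many other points, this curve is covered by the disc. So \S\ref{w1} proves the second part of Theorem \ref{main3}.

For the first part put $f=\Pi\circ W\circ P'$, which is smooth and equivariant. By \S\ref{w3}, $P'=P\circ f$ at every point where $dP'\ne0$. These points are dense, so the equality holds everywhere. Since $P$ is a holomorphic immersion, $f$ is holomorphic. It is unique by (\ref{retract}). The holomorphic function $\psi\circ f$, where $\psi=z^{-1/5}$, is one valued on a finite \'etale covering of $S$ and omits the fifth roots of unity. By the big Picard theorem in the form of \cite{bor} it is algebraic. Hence $z\circ f$ is algebraic.\qed

\medskip
We turn to Corollary \ref{cor}. Shrinking $S$ does not change the image of $\rho$. Clearly (c) implies (b). By \cite[\S1]{del}, an irreducible summand of the local system of a polarizable variation carries a polarizable complex variation, which is unique up to renumbering. So (b) implies (a).

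Assume (a). By uniqueness we can number the Hodge components $H^0,\ldots,H^l$ so that $H^0\neq0$ and $\overline{H^p}=H^{l-p}$. None of them is zero, by transversality and irreducibility. By Schur's lemma the polarization is a real multiple of $h$. Its signs alternate and $h(\bar u,\bar u)=-h(u,u)$, so $l$ is odd. The Hodge numbers are therefore $(2,2)$ or $(1,1,1,1)$. The involution
$$
K=\begin{pmatrix}-1&0&0&0\\0&1&0&0\\-5&0&1&0\\0&0&0&-1\end{pmatrix}
$$
changes the sign of $h$ and satisfies $KM_jK=M_j^{-1}$ for $j=0,1$. Replacing $\rho$ by $K\rho K$ if necessary, we obtain an equivariant period map to $\uhp_2$ or to $D$. It is not constant, because $V$ is irreducible. Theorem \ref{main3} excludes the first case and gives (c) in the second. Finally, a dominant morphism of smooth varieties maps the fundamental group onto a subgroup of finite index.\qed

\subsection{Other families}
Apart from the algebraicity of $z\circ f$, the proofs of Theorems \ref{main1} and \ref{main3} use only two properties of the equation (\ref{pf}): the lower bound for $\alpha$, and the fact that $\beta$ is not identically zero. They give the following statement.

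\begin{theo}\label{general}
Let $\Gamma\subset\Sp(4,\R)$ be a subgroup acting holomorphically on the upper half plane $\uhp$, and let $P:\uhp\to D$ be an equivariant horizontal holomorphic map. Assume that $\beta$ is not identically zero and that the Poincar\'e norm of $\alpha$ is bounded below by a positive constant. Then Theorem \ref{main1} holds for $P$, and so does Theorem \ref{main3} without the assertion about $z\circ f$.
\end{theo}

For a variation on an algebraic orbifold curve with quasi-unipotent local monodromies, the lower bound follows from Filip's Assumption A. This assumption says that $\alpha$ has no zeros and that it has a non-zero residue at each cusp. At a cusp, pass to a covering with unipotent monodromy $e^N$. Then $N$ maps the graded piece $F^2/F^3$ of the limit mixed Hodge structure onto its dual $F^1/F^2$, so the former has weight four. By \cite[\S6]{sch}, a local generator of $F^2/F^3$ has squared norm $O(y)$. The lower bound follows as in Proposition \ref{cusps}.

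Filip \cite{fil} verifies Assumption A for the seven thin families of \cite{bt}, so Theorem \ref{general} applies to all of them. The other seven hypergeometric families have arithmetic monodromy \cite{sv,sin}. Their groups contain the monodromy of a universal family of abelian surfaces, and so the second part of Theorem \ref{main3} fails for them. Among the fourteen hypergeometric families, Theorem \ref{main3} therefore characterizes the thin ones.

\end{document}
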